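\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathcal I}
\newcommand{\C}{\mathcal C}
\newcommand{\Ray}{\mathcal R}
\newcommand{\B}{\mathcal B}
\newcommand{\X}{\mathcal X}
\newcommand{\V}{\mathcal V}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\Sky}{\operatorname{Sky}}
\newcommand{\Hess}{\operatorname{Hess}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Inverse scattering with space-like infinity]{Inverse scattering for non-linear wave equations on asymptotically de Sitter space-times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the small-data scattering operator of a semilinear wave equation determines a space-time whose past and future conformal infinities are compact and space-like. The manifold, the metric, the potential and the coefficient of the non-linearity are recovered up to the conformal gauge of the equation, in all dimensions $1+n\ge3$ and for all powers $\kappa\ge3$. The class contains asymptotically de Sitter space-times and closed cosmologies with particle horizons. Light rays may have any number of conjugate points, and whole light cones may refocus. In this generality the linear problem has no unique solution, and no fixed order of non-linear interaction is sufficient. We use interacting waves to place thin lenses along a light ray, and recover the order of the lenses by factorizing a matrix polynomial.
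\end{abstract}

\maketitle
\tableofcontents

\section{Introduction: inverse scattering with space-like infinity}

This paper concerns inverse scattering on space-times whose conformal infinity is space-like, as is the case when the cosmological constant is positive. A wave then has two radiation fields on the past infinity $\I^-$ and two on the future infinity $\I^+$, and the scattering operator maps the first pair to the second. For linear equations on asymptotically de Sitter spaces this operator was constructed by Vasy \cite{Va}.

Kurylev, Lassas and Uhlmann \cite{KLU} discovered that the interaction of waves in a non-linear equation allows one to recover a time-dependent metric from local measurements. Their method of higher order linearization has been extended to lower order coefficients and general non-linearities \cite{LUW,FO,LLPT,CLZ}, and to disjoint sources and receivers \cite{FLO}. For recent positive and negative results on linear equations, see \cite{ORS,OS}.

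The works closest to ours are those of Alexakis, Isozaki, Lassas and Tyni \cite{AILT} and of Hintz, S\'a Barreto, Uhlmann and Zhang \cite{HSUZ}. Both recover a metric from non-linear scattering data given on a light-like infinity. The idea of \cite{AILT} is to compactify the space-time conformally, and then to let interacting waves convert the data at infinity into measurements inside the space-time. We follow the same plan.

The reconstructions in \cite{KLU,FLO,AILT,HSUZ} allow conjugate points, but they rest on first arrivals: they proceed in steps, each of which uses light rays before their cut points. In \cite{AILT,HSUZ} such rays are available because $\I^-$ and $\I^+$ meet at spatial infinity. The cosmological models in \cite{AILT} are accordingly assumed to have no particle horizons. In \cite{FLO}, a causal condition on the source and receiver curves plays the same role.

When infinity is space-like, $\I^-$ and $\I^+$ are disjoint, and there may be no such rays at all. By a theorem of Galloway \cite{Ga}, de Sitter space is the only four-dimensional asymptotically simple vacuum space-time with positive cosmological constant that contains an inextendible achronal light ray. Thus in the non-trivial vacuum perturbations of de Sitter space \cite{Fr}, every ray from $\I^-$ to $\I^+$ passes a cut point. It may even happen that different points lie on exactly the same light rays. This is the known obstruction to recovering a space-time from its light cones, see \cite{BIL,La} and \cite[Sec.~4]{AILT}. To our knowledge, the following problem has remained open.

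\medskip
{\it Inverse scattering problem:} Does the scattering operator of a non-linear wave equation determine a spatially closed space-time with space-like past and future infinities?
\medskip

We answer it affirmatively, with no assumption on the light rays.

\subsection{A model scattering problem}

We use the signature $(-,+,\dots,+)$, write $\square_g=-\operatorname{div}_g\nabla$, and denote the scalar curvature by $R_g$. De Sitter space is $(0,\pi)\times\mathbb S^3$ with the metric $(\sin T)^{-2}(-dT^2+g_{\mathbb S^3})$. The following definition generalizes this compactification.

\begin{definition}\label{def:N}
A space-time $(M,g_M)$ of dimension $1+n\ge3$ has \emph{compact space-like infinities} if $M$ is the interior of a compact connected manifold with boundary $N$, and
\begin{itemize}
\item[(i)] for some positive $\omega\in C^\infty(M)$, the metric $g=\omega^2g_M$ extends to a smooth Lorentzian metric on $N$;
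\item[(ii)] there is a smooth $\mathbf t:N\to[-1,1]$ with $d\mathbf t$ time-like and $\p N=\I^-\cup\I^+$, where $\I^\pm=\mathbf t^{-1}(\pm1)$.
\end{itemize}
It is \emph{asymptotically de Sitter} if, in addition, $\omega$ extends to a smooth boundary defining function with $g^{-1}(d\omega,d\omega)=-1$ on $\p N$.
\end{definition}

The time orientation is the one in which $\mathbf t$ increases, and $\nu$ denotes the future unit normal of $\I^\pm$ in the metric $g$. Whenever two space-times are compared, their past infinities are identified by an isometry of the Riemannian metrics induced by $g$, and so are their future infinities. Nothing else is assumed to agree, not even the derivatives of the metrics at infinity.

For $n=3$ and an integer $\kappa\geq3$, consider
\begin{equation}\label{eq:model}
\square_{g_M}u+\tfrac16R_{g_M}u+u^\kappa=0 .
\end{equation}
The radiation fields of $u$ are the Cauchy data of $u/\omega$ on $\I^\pm$.

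\begin{theorem}\label{thm:model}
Suppose that \eqref{eq:model} has the same scattering operator, for small radiation fields, on two asymptotically de Sitter space-times of dimension $1+3$. If $\kappa\ge4$, the space-times are isometric. If $\kappa=3$, they are conformally diffeomorphic.
\end{theorem}

For $\kappa=3$ the equation is conformally invariant, so the conformal factor cannot be recovered.

\subsection{The scattering operator on manifolds with space-like infinities}

Let $n\ge2$, let $\kappa\ge3$ be an integer, and put
\[
\xi_n=\frac{n-1}{4n},\qquad \mu=\frac{\kappa(n-1)-(n+3)}2 .
\]
We study the equation
\begin{equation}\label{eq:phys}
\square_{g_M}u+\xi_nR_{g_M}u+d\,u+a\,u^\kappa=0\quad\text{on }M
\end{equation}
with real coefficients. We call $(a,d)$ \emph{admissible} if $a$ vanishes nowhere in $M$ and the functions
\[
A=\omega^\mu a,\qquad D=\omega^{-2}d
\]
extend smoothly to $N$. By the transformation law of the conformal wave operator, $u$ solves \eqref{eq:phys} if and only if $\omega^{-(n-1)/2}u$, which we again denote by $u$, solves
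\begin{equation}\label{eq:main}
\square_gu+Bu+Au^\kappa=0,\qquad B=\xi_nR_g+D .
\end{equation}

Fix $k>n/2+1$ and let $\mathcal H^k=H^k\times H^{k-1}$. For small $h\in\mathcal H^k(\I^-)$, equation \eqref{eq:main} has a unique solution on $N$ with $(u,\p_\nu u)|_{\I^-}=h$, see Section \ref{sec:direct}. The \emph{scattering operator} is
\[
S(h)=(u,\p_\nu u)|_{\I^+}.
\]

\subsection{Main result}

\begin{theorem}\label{thm:main}
Let $(M_j,g_{M_j})$, $j=1,2$, be space-times with compact space-like infinities, and let $(a_j,d_j)$ be admissible. The scattering operators $S_1$ and $S_2$ agree near zero if and only if there are a diffeomorphism $\Psi:N_1\to N_2$ and a positive $\Omega\in C^\infty(N_1)$, with $\Psi=\mathrm{id}$, $\Omega=1$ and $d\Omega=0$ on $\p N_1$, such that
\begin{equation}\label{eq:gauge}
\Psi^*g_2=\Omega^2g_1,\qquad \Psi^*A_2=\Omega^\mu A_1,\qquad \Psi^*D_2=\Omega^{-2}D_1 .
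\end{equation}
In that case, with $\Theta=\Omega\,\omega_1/\Psi^*\omega_2$,
\begin{equation}\label{eq:gaugephys}
\Psi^*g_{M_2}=\Theta^2g_{M_1},\qquad \Psi^*a_2=\Theta^\mu a_1,\qquad \Psi^*d_2=\Theta^{-2}d_1 .
\end{equation}
\end{theorem}

The results quoted above use interactions of one fixed order to find the metric. Our proof uses all orders, and Theorem \ref{thm:main} would be false for any bounded order.

\begin{theorem}\label{thm:sharp}
Let $n=\kappa=3$ and $m\ge0$. There is an asymptotically de Sitter space-time with two admissible pairs $(a_1,0)$ and $(a_2,0)$, not related as in Theorem \ref{thm:main}, such that $S_1(h)-S_2(h)=O(\|h\|^{2m+3})$ as $h\to0$.
\end{theorem}

\subsection{Examples}\label{sec:ex}

\noindent{\bf Example 1.} Let $n=\kappa=3$, $d=0$, and $N=[0,T_0]\times\mathbb S^3$ with $g=-dT^2+g_{\mathbb S^3}$. Choose $\omega=\sin T$ near $T=0$ and $\omega=\sin(T_0-T)$ near $T=T_0$, so that both ends are exactly de Sitter. Here $B=1$, and every solution of the linear equation satisfies
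\begin{equation}\label{eq:period}
u(T+\pi,-y)=-u(T,y).
\end{equation}
Hence $T_0=\pi$ and $T_0=3\pi$ give the same linear scattering operator. The two space-times are not conformal, since only the second has light rays with conjugate points. So the linear inverse problem has no unique solution.

Now take $a=1$ in the first space-time and $a=1/3$ in the second. The cubic term of $S$ is given by integrals $\int_N a\,u_1u_2u_3u_4\,dV$ of four linear waves, and by \eqref{eq:period} these agree as well. Theorem \ref{thm:main} nevertheless distinguishes the two space-times.

\medskip
\noindent{\bf Example 2.} Let $g_M=-dt^2+\varsigma(t)^2g_\Sigma$ on $(0,\infty)\times\Sigma$, where $\Sigma$ is a closed connected 3-manifold and $\int_0^\infty dt/\varsigma<\infty$. This includes a Big Bang with particle horizons followed by exponential expansion. Definition \ref{def:N} holds with $\omega=1/\varsigma$, and $(a,d)=(1,0)$ is admissible for $\kappa=3$. The same is true after any perturbation of $g$ that is smooth on $N$ and keeps $d\mathbf t$ time-like.

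\medskip
\noindent{\bf Example 3.} For $\omega=1$, the operator $S$ is the evolution map from one compact Cauchy surface to another. Thus the initial-to-final state map of \eqref{eq:main} determines, up to gauge, the space-time between the two surfaces and the smooth coefficients $A$ and $B$.

\subsection{Reduction of the scattering measurements to potentials inside the space-time}

A conformal change can alter the normal derivative on $\p N$, so it is convenient to enlarge the class of problems. A \emph{wave system} $(N,g,B,A,r)$ consists of $(N,g)$ as in Definition \ref{def:N} and real functions $B,A\in C^\infty(N)$ and $r\in C^\infty(\p N)$, with $A\neq0$ in $M$. Its Cauchy data and its scattering operator are
\[
\C^\pm u=(u,\p_\nu u+ru)|_{\I^\pm},\qquad S:\C^-u\mapsto\C^+u,
\]
where $u$ solves $\square_gu+Bu+Au^\kappa=0$. For $W\in C^\infty(N)$, let $E(W):\C^-u\mapsto\C^+u$ be the scattering operator of the \emph{linear} equation $(\square_g+B+W)u=0$.

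The light rays are parametrized by the unit cosphere bundle $\Ray=S^*\I^-$. In \eqref{eq:W} below we associate with each $f\in C^\infty(\Ray;\mathbb C)$ a real potential $W[f]$. It equals $A$ times a weighted integral of $f$ over the rays through the given point.

\begin{theorem}\label{thm:red}
If two wave systems have the same scattering operator near zero, then for all $f\in C^\infty(\Ray;\mathbb C)$ and all $m\ge0$,
\[
\p_\tau^mE_1(\tau W_1[f])\big|_{\tau=0}=\p_\tau^mE_2(\tau W_2[f])\big|_{\tau=0}
\]
on smooth Cauchy data.
\end{theorem}

In other words, the data at infinity tell us how linear waves would scatter if certain potentials were inserted into the unknown space-time.

\subsection{Outline of the proofs}

Theorem \ref{thm:red} is proved in Section \ref{sec:red} by sending Gaussian beams through a background wave and inducting on $m$. The underlying effect, that the intensity of a wave acts as a potential, is familiar in optics and was used for an inverse problem by S\'a Barreto and Stefanov \cite{SS}. Gaussian beams were combined with higher order linearization in \cite{FO,FLO}.

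In Section \ref{sec:lens} we fix a ray $\gamma$ and concentrate $f$ near finitely many rays that cross it. The potential then acts on $\gamma$ as a sequence of thin lenses. A chosen ray may cross $\gamma$ several times, at places that we do not control, and each crossing produces a lens. The data determine the transfer matrix of the whole sequence, which is a polynomial in $\tau$. If the lenses are close enough to each other, this polynomial determines all of them in their correct order. This is a matrix analogue of the classical recovery of a string with beads by Stieltjes continued fractions \cite{GK}.

In Section \ref{sec:proof} the ordering is used to separate points that lie on the same light rays, which gives $\Psi$. The strengths of the lenses give $A$, and a second use of the same polynomial structure gives $B$. The facts on Gaussian beams that we need are collected in Appendix \ref{sec:app}.

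\section{Geometric preliminaries and notations}

\subsection{The extended manifold and the direct problem}\label{sec:direct}

The flow of $\nabla\mathbf t$ identifies $N$ with $[-1,1]\times\Sigma$, where $\Sigma$ is closed. We extend $g$ and all coefficients smoothly beyond both infinities to $N_{\rm ext}=(-1-\epsilon,1+\epsilon)\times\Sigma$, keeping $d\mathbf t$ time-like. The level sets of $\mathbf t$ are then Cauchy surfaces of $N_{\rm ext}$. The choice of the extension plays no role.

The linear Cauchy problem is therefore well posed on $N$ in both time directions, with energy estimates in every $\mathcal H^k$, see \cite{Ri}. Since $H^k(\Sigma)$ is an algebra, the implicit function theorem solves \eqref{eq:main} for small data. The solution depends analytically on the data and on small changes of $B$. The estimate $\|u^\kappa\|_{H^l}\le C_l\|u\|_{L^\infty}^{\kappa-1}\|u\|_{H^l}$ shows that smooth data give smooth solutions. Applying the implicit function theorem in each $H^l$, we see that these depend smoothly, in $C^\infty(N)$, on finite-dimensional parameters. Derivatives with respect to the data are extended to complex directions by multilinearity.

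For Cauchy data $h=(h_0,h_1)$ and $h'=(h_0',h_1')$ on $\I^\pm$, put
\[
\sigma_\pm(h,h')=\int_{\I^\pm}(h_1h_0'-h_0h_1')\,dS .
\]
In any wave system, Green's formula reads
\begin{equation}\label{eq:green}
\int_N(v\,\square_gu-u\,\square_gv)\,dV=\sigma_+(\C^+u,\C^+v)-\sigma_-(\C^-u,\C^-v).
\end{equation}

\subsection{Light rays and skies}

For $z=(y,\eta)\in T^*\I^-\setminus0$, let $\gamma_z$ be the geodesic of $g$ with $\gamma_z(0)=y$ and $\dot\gamma_z(0)=\eta^\sharp+|\eta|\nu$. Along it, $\dot{\mathbf t}>0$ and $|\ddot{\mathbf t}|\le C\dot{\mathbf t}^2$ by compactness. Hence it reaches $\I^+$ at a finite parameter value $L(z)$. Let $\alpha(z)\in T^*\I^+$ be the tangential part of $\dot\gamma_z(L(z))^\flat$.

Let $\B\to N$ be the sphere bundle of future light-like directions. The map $(\zeta,s)\mapsto(\gamma_\zeta(s),[\dot\gamma_\zeta(s)])$ is a diffeomorphism from $\{(\zeta,s):\zeta\in\Ray,\ 0\le s\le L(\zeta)\}$ onto $\B$, and we identify the two spaces. Let $\Gamma:\B\to\Ray$ be the submersion $(\zeta,s)\mapsto\zeta$. The \emph{sky} of $x\in N$ is the set of rays through $x$,
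\[
\Sky(x)=\Gamma(\B_x)\subset\Ray .
\]
It is an embedded $(n-1)$-sphere that depends continuously on $x$.

Fix $z\in\Ray$ and write $\gamma=\gamma_z$ and $L=L(z)$. Varying $z$ identifies $T_z(T^*\I^-)$ with the space of Jacobi fields satisfying $g(J',\dot\gamma)=0$, modulo $\dot\gamma$. Let $\V$ be the space of Jacobi fields orthogonal to $\dot\gamma$, modulo $\dot\gamma$ and $s\dot\gamma$. It corresponds to the kernel of the form $\eta\,dy$ modulo the radial direction, that is, to the contact hyperplane in $T_z\Ray$. In particular, $\V$ is the same space for both wave systems.

The elements of $\V$ are the solutions of the Jacobi equation in the \emph{screen bundle} $\dot\gamma^\perp/\R\dot\gamma$, which has rank $n-1$. Those that vanish at $s$ form the subspace
\[
\ell(s)=T_z\Sky(\gamma(s))\subset\V .
\]
A non-zero element of $\ell(s)$ has non-zero derivative at $s$. Hence $s\mapsto\ell(s)$ is an immersed curve in the Grassmannian, and there is $\delta>0$ such that
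\begin{equation}\label{eq:trans}
\V=\ell(s)\oplus\ell(s')\quad\text{for }0<|s-s'|<\delta .
\end{equation}

All points that have the same sky as $x$ lie on every ray through $x$, so by \eqref{eq:trans} there are finitely many of them. We list them in the order of increasing $\mathbf t$ and call the position of $x$ in this list its \emph{rank}. A point of $N$ is determined by its sky and its rank.

\subsection{Lenses}

Let $W\in C^\infty(N)$ be real and vanish near the base point of $z\in T^*\I^-\setminus0$. Let $x_{\tau,z}(s)$ solve
\begin{equation}\label{eq:newton}
D_s\dot x=-\tfrac\tau2\nabla W(x)
\end{equation}
with the same initial position and velocity as $\gamma_z$. Then $g(\dot x,\dot x)+\tau W=0$. For small real $\tau$, this curve crosses the level sets of $\mathbf t$ transversally and reaches $\I^+$. Its tangential momentum there defines a local symplectic map $\alpha_\tau$ with $\alpha_0=\alpha$.

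We call $W$ a \emph{lens} for $\gamma=\gamma_z$ if $W$ and $dW$ vanish on $\gamma$ and $W$ vanishes near both endpoints of $\gamma$. In this case $x_{\tau,z}=\gamma$ for all $\tau$, and the linearization of \eqref{eq:newton} is
\begin{equation}\label{eq:jac}
J''+R(J,\dot\gamma)\dot\gamma+\tfrac\tau2K(s)J=0,\qquad K(s)=\Hess W(\gamma(s)).
\end{equation}
Here and below we identify symmetric forms with endomorphisms. The solutions of \eqref{eq:jac}, and hence $d\alpha_\tau(z)$, are entire functions of $\tau$.

Since $K\dot\gamma=0$, equation \eqref{eq:jac} descends to the screen bundle. The solution that equals $J\in\V$ near $s=0$ equals some $T(\tau)J\in\V$ near $s=L$. We call $T(\tau)$ the \emph{transfer matrix}. It is the map induced on $\V$ by $d\alpha(z)^{-1}d\alpha_\tau(z)$.

\section{The scattering operator and the induced potentials}\label{sec:red}

For $\zeta=(y,\eta)\in\Ray$, define a phase near $y$ on $\I^-$ by $\psi_\zeta(\exp_yY)=\eta(Y)+\frac i2|Y|^2$. Let $e^{i\lambda\varphi}b_0$ be the leading term of the Gaussian beam along $\gamma_\zeta$ with this initial phase, see Lemma \ref{lem:beam} with $\tau=0$. On the ray, $\varphi=0$ and $b_0\ne0$. The function
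\[
c(\zeta,s)=b_0(\gamma_\zeta(s))^{\kappa-3}
\]
is smooth and nowhere zero on $\B$, and it depends only on $g$.

Fix a smooth positive density $d\zeta$ on $\Ray$, and write $ds\,d\zeta=dm_x\,dV(x)$ on $\B$. Here $dm_x$ is a smooth positive density on the fibre $\B_x$. For $f\in C^\infty(\Ray;\mathbb C)$ we define
\begin{equation}\label{eq:W}
W[f](x)=A(x)\,\Re\int_{\B_x}(f\circ\Gamma)\,c\,dm_x .
\end{equation}
Then $W[f]\in C^\infty(N)$, and for real $\chi\in C^\infty(N)$,
\begin{equation}\label{eq:Wdual}
\int_NW[f]\,\chi\,dV=\Re\int_\Ray f(\zeta)\int_0^{L(\zeta)}c(\zeta,s)\,(A\chi)(\gamma_\zeta(s))\,ds\,d\zeta .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:red}]
We work in either system and omit the index $j$. Let $W=W[f]$, and let $S^\tau$ be the scattering operator of
\[
\square_gu+(B+\tau W)u+Au^\kappa=0 .
\]
Fix a ball around zero in $\mathcal H^k$ on which $S_1=S_2$ and on which both operators $S^\tau_j$ are defined for small $|\tau|$. Below, $h$ ranges over the smooth real elements of this ball. We prove by induction that
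\begin{equation}\label{eq:ind}
\p_\tau^mS_1^\tau(h)|_{\tau=0}=\p_\tau^mS_2^\tau(h)|_{\tau=0}\quad\text{for all }h .
\end{equation}
Since $E(\tau W)$ is the derivative of $S^\tau$ at $h=0$, this proves the theorem.

The case $m=0$ is the hypothesis. Assume \eqref{eq:ind} for some $m$, and call a function of $(\tau,h)$ \emph{known} if its $m$-th $\tau$-derivative at $\tau=0$ is the same in both systems for all $h$. Derivatives in $h$ of known functions are known. We have to show that $\p_\tau S^\tau(h)$ is known.

Let $u$ be the solution with $\C^-u=h$, and let
\[
P=\square_g+B+\tau W+\kappa Au^{\kappa-1}
\]
be the linearized operator. Fix smooth real data $h'$ on $\I^+$, and let $v$ solve $Pv=0$ with $\C^+v=h'$. For $\zeta\in\Ray$ and $0\le l\le\kappa-3$, put
\[
I_l(\zeta;\tau,h)=\int_0^{L(\zeta)}\big(b_0^{\,l}\,A\,u^{\kappa-2-l}\,v\big)(\gamma_\zeta(s))\,ds .
\]
We claim that all $I_l$ are known.

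Let $h_\lambda$ be the wave packet \eqref{eq:packet} with phase $\psi_\zeta$. It is the same for both systems. The derivative of $u$ with respect to $h$ in the direction $h_\lambda$ is the solution $w_\lambda$ of $Pw_\lambda=0$ with $\C^-w_\lambda=h_\lambda$. Differentiating once more in the direction $\bar h_\lambda$ and using \eqref{eq:green}, we get
\[
\sigma_+\big(D^2S^\tau(h)[h_\lambda,\bar h_\lambda],h'\big)=-\kappa(\kappa-1)\int_NAu^{\kappa-2}v\,|w_\lambda|^2\,dV .
\]
The left side is known. By Lemma \ref{lem:packet}(i) and \eqref{eq:flux}, the integral on the right, multiplied by $\lambda^{n/2}$, tends to $C_{\psi_\zeta}I_0$ together with all its $\tau$-derivatives. The constant $C_{\psi_\zeta}>0$ is the same in both systems. Thus $I_0$ is known.

Suppose that $I_l$ is known and $l<\kappa-3$. The derivative $v_\lambda$ of $v$ in the direction $h_\lambda$ solves
\[
Pv_\lambda=-\kappa(\kappa-1)Au^{\kappa-2}v\,w_\lambda,\qquad\C^+v_\lambda=0 .
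\]
By Lemma \ref{lem:packet}, $w_\lambda=b_0+O(\lambda^{-1})$ and $v_\lambda=O(\lambda^{-1})$ on $\gamma_\zeta$, with all $\tau$-derivatives. Hence $DI_l[h_\lambda]\to(\kappa-2-l)I_{l+1}$ with all $\tau$-derivatives, and $I_{l+1}$ is known. This proves the claim.

Finally, $P\p_\tau u=-Wu$ and $\C^-\p_\tau u=0$. By \eqref{eq:green} and \eqref{eq:Wdual},
\[
\sigma_+(\p_\tau S^\tau(h),h')=-\int_NWuv\,dV=-\Re\int_\Ray f(\zeta)\,I_{\kappa-3}(\zeta;\tau,h)\,d\zeta .
\]
The right side is known and $h'$ is arbitrary, so \eqref{eq:ind} holds for $m+1$.
\end{proof}

\section{High-frequency analysis of the induced potentials}\label{sec:lens}

Throughout this section we consider two wave systems with the same scattering operator near zero. The rays with initial covector $z$ are denoted by $\gamma_z^1$ and $\gamma_z^2$.

\subsection{The data determine the transfer matrices}

\begin{lemma}\label{lem:id}
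Let $z=(y,\eta)\in T^*\I^-\setminus0$, and suppose that $W_j=W_j[f]$ vanish near $y$. Let $U_j$ be the beams of Lemma \ref{lem:beam} for $\square_{g_j}+B_j+\tau\lambda^2W_j$, with the same initial phase $\psi$ at $z$. Then
\[
\Delta(\tau,\lambda)=\sigma_+(\C_1^+U_1,\C_2^+\overline U_2)-\sigma_-(\C_1^-U_1,\C_2^-\overline U_2)
\]
satisfies $\p_\tau^m\Delta(0,\lambda)=O(\lambda^{-\infty})$ for every $m$.
\end{lemma}

\begin{proof}
Let $u_j$ be the exact solution with $\C_j^-u_j=\C_j^-U_j$, and put $\rho_m=\p_\tau^m(u_j-U_j)|_{\tau=0}$. Then $\rho_m$ has zero Cauchy data on $\I^-$ and
\[
(\square_{g_j}+B_j)\rho_m=-m\lambda^2W_j\rho_{m-1}+O(\lambda^{-\infty}).
\]
By the energy estimates and induction, $\rho_m=O(\lambda^{-\infty})$ in $C^\infty(N_j)$. The $\tau$-derivatives of $U_j$ grow at most polynomially in $\lambda$, so we may replace $U_j$ by $u_j$ in $\Delta$.

With $h_j=\C_j^-u_j$, the resulting expression is
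\[
\sigma_+\big(E_1(\tau\lambda^2W_1)h_1,\,E_2(\tau\lambda^2W_2)\bar h_2\big)-\sigma_-(h_1,\bar h_2).
\]
By Theorem \ref{thm:red}, its Taylor series at $\tau=0$ does not change if $E_2(\tau\lambda^2W_2)$ is replaced by $E_1(\tau\lambda^2W_1)$. After this replacement it vanishes by \eqref{eq:green}.
\end{proof}

\begin{proposition}\label{prop:transfer}
The two systems have the same map $\alpha$. If $z\in\Ray$ and $W_j[f]$ is a lens for $\gamma_z^j$, $j=1,2$, then the transfer matrices satisfy $T_1(\tau)=T_2(\tau)$ for all $\tau\in\R$.
\end{proposition}

\begin{proof}
We multiply the two terms of $\Delta$ by $\frac i2\lambda^{n/2-1}$ and substitute $y'=\lambda^{-1/2}Y$ in normal coordinates on $\I^\pm$ centred at the endpoints of the rays. At such an endpoint, $\p_\nu\varphi$ equals minus the length of the tangential momentum. The terms containing $r_j$ are of lower order. The term on $\I^-$ therefore tends to the constant $C_\psi>0$ of \eqref{eq:flux}.

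First take $f=0$ and any $z\in T^*\I^-\setminus0$. If the two rays end at different points, the term on $\I^+$ tends to zero. If they end at the same point with different covectors, it tends to zero by the Riemann--Lebesgue lemma. Both cases contradict Lemma \ref{lem:id}. Hence the rays have the same exit covector $\alpha(z)=(y^+,\eta^+)$.

Now let $W_j[f]$ be lenses. On $\I^+$ the phases have the form
\[
\varphi_j=\eta^+\cdot y'+\tfrac12H_j(\tau)y'\cdot y'+O(|y'|^3),
\]
where the constant and linear terms depend neither on $j$ nor on $\tau$. By dominated convergence, the term on $\I^+$ tends, with all $\tau$-derivatives, to
\[
|\eta^+|\int_{\R^n}G_1\overline G_2\,dY,\qquad G_j(\tau,Y)=b_{0,j}(\tau;y^+)\,e^{\frac i2H_j(\tau)Y\cdot Y}.
\]
The term on $\I^-$ converges in the same sense. By \eqref{eq:flux}, $|\eta^+|\,\|G_j\|^2_{L^2}=C_\psi$. Lemma \ref{lem:id} now shows that $\|G_1-G_2\|_{L^2}^2$ vanishes to infinite order at $\tau=0$.

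Both $H_j$ and $b_{0,j}$ are obtained from differential equations along the fixed ray $\gamma^j_z$ whose coefficients are analytic in $\tau$. So $\|G_1-G_2\|^2_{L^2}$ is real-analytic near $0$, and $H_1(\tau)=H_2(\tau)$ for small $\tau$.

By Lemma \ref{lem:beam}(iii), the real symplectic map $\Pi(\tau)=d\alpha_{2,\tau}(z)^{-1}d\alpha_{1,\tau}(z)$ then preserves the graph of $\Hess\psi(y)$. By analyticity this holds for all real $\tau$. As $\psi$ varies, these graphs fill an open subset of the complex Lagrangian Grassmannian, which is a connected complex manifold. So $\Pi(\tau)$ preserves every Lagrangian subspace.

Each line is an intersection of Lagrangian subspaces, so $\Pi(\tau)$ is a scalar, and hence $\Pi(\tau)=\pm1$. Since $\Pi(0)=1$, continuity gives $\Pi(\tau)=1$. This implies $T_1=T_2$.
\end{proof}

\subsection{Construction of thin lenses}

Fix $z\in\Ray$ and write $\gamma^j=\gamma^j_z$ and $L_j=L_j(z)$. Let
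\[
\X_j=\{(s,\theta):0\le s\le L_j,\ \theta\in\B_{\gamma^j(s)}\},\qquad\X=\X_1\sqcup\X_2 .
\]
Then $\X$ is a compact $n$-manifold with boundary. Let $e:\X\to\Ray$ be given by the maps $\Gamma_j$. Its image $X=e(\X)$ is the set of rays that meet $\gamma^1$ in $N_1$ or $\gamma^2$ in $N_2$.

The kernel of $d\Gamma_j$ is the direction of the geodesic flow, which is tangent to $\X_j$ only where $\theta=[\dot\gamma^j(s)]$. So $e$ is an immersion outside $e^{-1}(z)$, and $e^{-1}(\zeta)$ is finite for $\zeta\ne z$. Note that $z\in e(\p\X)$.

We call $\zeta\in X\setminus e(\p\X)$ \emph{regular} if $X$ is an $n$-dimensional submanifold of $\Ray$ near $\zeta$. The ray $\zeta$ may still cross $\gamma^1$ and $\gamma^2$ many times.

\begin{lemma}\label{lem:reg}
The points $p\in\X$ for which $e(p)$ is regular are dense in $\X$.
\end{lemma}

\begin{proof}
Let $O\subset\X$ be open and non-empty. The set $e(\p\X)$ is a finite union of $(n-1)$-spheres. After shrinking $O$, we may thus assume that $e|_O$ is an embedding whose image misses $e(\p\X)$.

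Choose $p\in O$ such that the number of preimages of $e(p)$ is minimal over $O$. Let $p_1=p,p_2,\dots,p_l$ be these preimages, and let $O_i$ be disjoint open neighborhoods of them on which $e$ is an embedding. By compactness, all preimages of points near $e(p)$ lie in $\bigcup O_i$, with at most one in each $O_i$.

By minimality, $p$ has a neighborhood $O'\subset O$ such that $e(O')\subset e(O_i)$ for every $i$. These are embedded submanifolds of the same dimension, so $e(O')$ is open in each $e(O_i)$. Hence $X$ coincides with $e(O')$ near $e(p)$.
\end{proof}

Let $\zeta_1,\dots,\zeta_q$ be distinct regular rays. Let
\[
0<s_{j,1}<\dots<s_{j,m_j}<L_j
\]
be the parameters at which at least one of them crosses $\gamma^j$ in $N_j$.

\begin{lemma}\label{lem:thin}
For every $\beta\in\mathbb C^q$ there are $f_\e\in C^\infty(\Ray;\mathbb C)$ such that $W_j[f_\e]$ is a lens for $\gamma^j$, $j=1,2$, for small $\e>0$. The Hessians $K_{j,\e}(s)$ of these lenses are bounded in $L^1$, their supports shrink to the points $s_{j,i}$, and they converge weakly to $\sum_iK_{j,i}\delta_{s_{j,i}}$ as $\e\to0$. Here
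\begin{equation}\label{eq:K}
K_{j,i}=A_j(\gamma^j(s_{j,i}))\sum_a\Re(\beta_ac_{j,i,a})\,k_{j,i,a},
\end{equation}
and the sum is over those $a$ for which $\zeta_a$ passes through $\gamma^j(s_{j,i})$.

The numbers $c_{j,i,a}$ are non-zero. Each form $k_{j,i,a}$ is positive semidefinite, and its kernel is spanned by $\dot\gamma^j(s_{j,i})$ and the direction of $\zeta_a$ at that point. Neither depends on $\beta$. If $(N_1,g_1)=(N_2,g_2)$, they do not depend on $j$.
\end{lemma}

\begin{proof}
By linearity it suffices to treat one regular ray $\zeta$ and $\beta\in\mathbb C$. We omit $j$. Choose coordinates $(\xi,\upsilon)\in\R^n\times\R^{n-1}$ on $\Ray$, centred at $\zeta$, in which $X=\{\upsilon=0\}$. Put
\[
f_\e=\beta\,|\upsilon|^2\,\e^{-n}\chi(\xi/\e)\,\tilde\chi(\upsilon).
\]
Here $\chi\in C_0^\infty(\R^n)$ has integral one, and $\tilde\chi$ has small support and equals one near $0$.

The skies of all points of $\gamma$ lie in $X$, where $f_\e$ and $df_\e$ vanish. So $W[f_\e]$ and $dW[f_\e]$ vanish on $\gamma$. For small $\e$, the support of $f_\e$ misses $e(\p\X)$, so $W[f_\e]$ vanishes near the endpoints. Thus it is a lens.

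Differentiating \eqref{eq:W} twice, we get for $V\in T_{\gamma(s)}N$
\[
K_\e(s)(V,V)=2A\,\Re\int_{\B_{\gamma(s)}}\beta\,\e^{-n}\chi(\xi\circ e/\e)\,\big|d(\upsilon\circ\Gamma)\tilde V\big|^2\,c\,dm ,
\]
where $\tilde V$ is any lift of $V$ to $\B$. Near each preimage $(s_i,\theta_i)$ of $\zeta$, the map $\xi\circ e$ is a coordinate system on $\X$. The $L^1$ bound, the shrinking of the supports and the convergence follow. In the limit, $c_i=c(\zeta,s_i')$ is the value of $c$ at the point $(\gamma(s_i),\theta_i)\in\B$, and $k_i(V,V)$ is a positive multiple of $|d(\upsilon\circ\Gamma)\tilde V|^2$ at that point.

It remains to find the kernel of $k_i$. The map $d(\upsilon\circ\Gamma)$ is onto $\R^{n-1}$ because $\Gamma$ is a submersion. It vanishes on $T\X$, which contains the vertical vectors and a lift of $\dot\gamma$, and on the direction of the geodesic flow, which lifts $\theta_i$. By counting dimensions, it induces an isomorphism $T_{\gamma(s_i)}N/\operatorname{span}(\dot\gamma,\theta_i)\to\R^{n-1}$.
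\end{proof}

Two distinct light-like directions are never orthogonal. So each $k_{j,i,a}$ is positive definite on the screen. The determinant of $K_{j,i}$ on the screen is therefore a non-zero polynomial in $(\Re\beta,\Im\beta)$. We call $\beta$ \emph{generic} if none of these determinants vanishes. Such $\beta$ are dense.

Consider \eqref{eq:jac} with $K=K_{j,\e}$ and with fixed $\tau$ and initial values. By Gronwall's inequality, the solutions are bounded in $C^1$. By the Arzel\`a--Ascoli theorem and Lemma \ref{lem:thin}, they converge uniformly, and in $C^1$ away from the points $s_{j,i}$. The limit is the continuous, piecewise Jacobi field with the jumps
\begin{equation}\label{eq:jump}
J'(s_{j,i}+0)-J'(s_{j,i}-0)=-\tfrac\tau2K_{j,i}J(s_{j,i}).
\end{equation}

For $J\in\V$, let $Z_{j,i}J\in\V$ be the class of the Jacobi field with value $0$ and derivative $-\frac12K_{j,i}J(s_{j,i})$ at $s_{j,i}$. For generic $\beta$,
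\begin{equation}\label{eq:Z}
\ker Z_{j,i}=\operatorname{ran}Z_{j,i}=\ell_j(s_{j,i}).
\end{equation}
Letting $\e\to0$ in Proposition \ref{prop:transfer}, we obtain for all $\tau$
\begin{equation}\label{eq:prod}
(1+\tau Z_{1,m_1})\cdots(1+\tau Z_{1,1})=(1+\tau Z_{2,m_2})\cdots(1+\tau Z_{2,1}).
\end{equation}

\subsection{Recovery of the order of the lenses}

\begin{proposition}\label{prop:fact}
Suppose that $s_{j,i+1}-s_{j,i}<\delta$ for all $i$ and $j$, where $\delta$ satisfies \eqref{eq:trans} for both rays. Then $m_1=m_2$, and $Z_{1,i}=Z_{2,i}$ for all $i$ and all $\beta\in\mathbb C^q$.
\end{proposition}

\begin{proof}
Let $\beta$ be generic. By \eqref{eq:trans} and \eqref{eq:Z}, $Z_{j,i+1}$ maps the range of $Z_{j,i}$ bijectively onto its own range. So the product $Z_{j,m_j}\cdots Z_{j,1}$ is non-zero and has kernel $\ell_j(s_{j,1})$. Comparing degrees and leading coefficients in \eqref{eq:prod} gives $m_1=m_2=:m$ and $\ell_1(s_{1,1})=\ell_2(s_{2,1})$.

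In particular, $Z_{1,1}Z_{2,1}=0$ and $Z_{2,1}^2=0$. Multiplying \eqref{eq:prod} on the right by $1-\tau Z_{2,1}$, we get
\[
(1+\tau Z_{1,m})\cdots(1+\tau Z_{1,2})\big(1+\tau(Z_{1,1}-Z_{2,1})\big)=(1+\tau Z_{2,m})\cdots(1+\tau Z_{2,2}).
\]
The right side has degree $m-1$. Hence
\[
Z_{1,m}\cdots Z_{1,2}\,(Z_{1,1}-Z_{2,1})=0 .
\]
The range of $Z_{1,1}-Z_{2,1}$ lies in $\ell_1(s_{1,1})$, on which $Z_{1,m}\cdots Z_{1,2}$ is injective. So $Z_{1,1}=Z_{2,1}$. We cancel this factor from \eqref{eq:prod} and repeat the argument.

This proves the claim for generic $\beta$. It follows for all $\beta$ because the $Z_{j,i}$ are real-linear in $\beta$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first record how a wave system transforms. Let $\Psi:N_1\to N_2$ be a diffeomorphism that is the identity on the boundary and satisfies $\Psi^*g_2=\Omega^2g_1$ with $\Omega>0$. Then $\Omega=1$ on $\p N_1$, since the induced metrics agree. The substitution $u\mapsto\Omega^{(n-1)/2}\Psi^*u$ turns the second system into the system $(N_1,g_1,\tilde B,\tilde A,\tilde r)$ with
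\begin{equation}\label{eq:transf}
\tilde B=\xi_nR_{g_1}+\Omega^2\Psi^*D_2,\qquad\tilde A=\Omega^{-\mu}\Psi^*A_2,\qquad\tilde r=r_2-\tfrac{n-1}2\p_\nu\Omega .
\end{equation}
It preserves the Cauchy data, and hence the scattering operator. In the theorem $r_1=r_2=0$, so this proves the ``if'' part. Formula \eqref{eq:gaugephys} follows from \eqref{eq:gauge} by substitution.

From now on we assume that $S_1=S_2$ near zero.

\medskip
{\it {\bf Step 1:} Matching the points of one light ray.}

Fix $z\in\Ray$. We claim that there is an increasing homeomorphism $\phi_z:[0,L_1]\to[0,L_2]$ such that
\begin{equation}\label{eq:sky}
\Sky_1(\gamma^1_z(s))=\Sky_2(\gamma^2_z(\phi_z(s))),\qquad 0\le s\le L_1 .
\end{equation}

By Lemma \ref{lem:reg}, there are distinct regular rays $\zeta_1,\zeta_2,\dots$ whose preimages under $e$ form a dense subset of $\X$. For all large $q$, Proposition \ref{prop:fact} applies to $\zeta_1,\dots,\zeta_q$ and gives an increasing bijection $s_{1,i}\mapsto s_{2,i}$ with $Z_{1,i}=Z_{2,i}$.

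By \eqref{eq:K}, and since $A_j\ne0$ in $M_j$, the map $Z_{j,i}$ depends on $\beta_a$ if and only if $\zeta_a$ passes through $\gamma^j(s_{j,i})$. So for each $a\le q$, the bijection maps the crossings of $\zeta_a$ with $\gamma^1$ onto its crossings with $\gamma^2$, in their order. Consequently, the bijections obtained for different $q$ are compatible.

Their union is an increasing bijection between dense subsets of $(0,L_1)$ and $(0,L_2)$. It extends to a homeomorphism $\phi_z$, and for all $a$ and $s$,
\[
\zeta_a\in\Sky_1(\gamma^1(s))\iff\zeta_a\in\Sky_2(\gamma^2(\phi_z(s))).
\]
Thus $e(s,\theta)\in\Sky_2(\gamma^2(\phi_z(s)))$ for a dense set of $(s,\theta)\in\X_1$, and by continuity for all of them. This is one inclusion in \eqref{eq:sky}. The other follows by symmetry.

\medskip
{\it {\bf Step 2:} Construction of the conformal diffeomorphism.}

All points with a given sky lie on each ray of that sky. Therefore any increasing homeomorphism satisfying \eqref{eq:sky} also preserves ranks. It follows that $\phi_z$ is unique, and that $\gamma^2_z(\phi_z(s))$ is the point of $N_2$ with the same sky and the same rank as $\gamma^1_z(s)$. In particular, this point does not depend on the ray chosen through $\gamma^1_z(s)$. We obtain a bijection
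\[
\Psi:N_1\to N_2,\qquad\Psi(\gamma^1_z(s))=\gamma^2_z(\phi_z(s)).
\]
It is the identity on $\I^-$, and by Proposition \ref{prop:transfer} also on $\I^+$.

Next we show that the map $\Phi:\B_1\to\B_2$, $\Phi(z,s)=(z,\phi_z(s))$, is continuous. Let $z_l\to z$. We parametrize the graph of $\phi_{z_l}$ by the sum of its two coordinates, which makes it a Lipschitz curve with a uniform constant. Any subsequence of these curves has a further subsequence that converges uniformly to a monotone curve from $(0,0)$ to $(L_1(z),L_2(z))$.

At each point $(s,s')$ of the limit curve, the skies of $\gamma^1_z(s)$ and $\gamma^2_z(s')$ coincide. By \eqref{eq:trans}, the curve therefore has no horizontal or vertical segments. So it is the graph of an increasing homeomorphism satisfying \eqref{eq:sky}, and this must be $\phi_z$. Hence $\Phi$ is continuous.

Let $\Lambda_j(z,s)=T_z\Sky_j(\gamma^j_z(s))$. This is a smooth map from $\B_j$ to the Grassmann bundle of $(n-1)$-planes in $T\Ray$. It is an immersion, because it covers the projection to $z$ and $s\mapsto\ell_j(s)$ is immersed. Using $N_{\rm ext}$, it extends to an immersion across the boundary, and so it has smooth local left inverses.

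By \eqref{eq:sky}, $\Lambda_2\circ\Phi=\Lambda_1$. As $\Phi$ is continuous, it is therefore smooth up to the boundary. Since $\Phi$ covers $\Psi$ and $\B_1\to N_1$ has smooth local sections, $\Psi$ is smooth. By symmetry, so is $\Psi^{-1}$.

The diffeomorphism $\Psi$ maps light rays to light rays, so $d\Psi$ maps light cones to light cones. Hence $\Psi^*g_2=\Omega^2g_1$ for a positive $\Omega\in C^\infty(N_1)$.

\medskip
{\it {\bf Step 3:} Recovery of the non-linear coefficient.}

We replace the second system by its transform \eqref{eq:transf}, and denote the new coefficients again by $B_2,A_2,r_2$. We now have two wave systems on the same $(N,g)$ with the same scattering operator, and Sections \ref{sec:red} and \ref{sec:lens} apply to them. It remains to prove that $A_1=A_2$, $B_1=B_2$ and $r_1=r_2$.

Fix a ray $\gamma=\gamma_z$ and choose $\zeta_1,\zeta_2,\dots$ as in Step 1. Now $s_{j,i}$, $c_{j,i,a}$ and $k_{j,i,a}$ do not depend on $j$. By \eqref{eq:K} and Proposition \ref{prop:fact}, $A_1=A_2$ at all crossing points. These are dense in $\gamma$ and $\gamma$ is arbitrary, so $A_1=A_2$. In particular $W_1[f]=W_2[f]$, and we drop the index $j$ from the lenses.

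\medskip
{\it {\bf Step 4:} An integral identity for the potentials.}

Put $p_0=B_2-B_1$ on $N$ and $p_\pm=\pm(r_1-r_2)$ on $\I^\pm$. For a parametrized curve $x$ in $N_{\rm ext}$ that crosses $\I^\pm$ transversally at $s=s_\pm$, define
\[
F(x)=\int_{s_-}^{s_+}p_0(x(s))\,ds+\sum_\pm\frac{p_\pm(x(s_\pm))}{|g(\dot x(s_\pm),\nu)|}.
\]
Let $\dot F(J)$ be the first variation of $F$ at $\gamma$ in the direction of a vector field $J$ along $\gamma$. It is the sum of $\int_0^Ldp_0(J)\,ds$ and a linear function of the values of $J$ and $J'$ at $0$ and $L$.

Let $W=W[f]$ be a lens for $\gamma$, and let $z'\in T^*\I^-$ be close to $z$. We apply Lemma \ref{lem:id} at $z'$. The two beams now have the same phase and the same leading amplitude. By \eqref{eq:green},
\[
\Delta(\tau,\lambda)=\int_Np_0\,U_1\overline U_2\,dV+\sum_\pm\int_{\I^\pm}p_\pm\,U_1\overline U_2\,dS+O(\lambda^{-\infty}),
\]
with all $\tau$-derivatives. By \eqref{eq:flux}, $\lambda^{n/2}\Delta\to C_\psi F(x_{\tau,z'})$ with all $\tau$-derivatives. Hence $F(x_{\tau,z'})$ vanishes to infinite order at $\tau=0$ for every $z'$ near $z$. In particular,
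\begin{equation}\label{eq:F0}
F(\gamma)=0 .
\end{equation}

We differentiate in $z'$ at $z$. Let $J$ be the variation field of the rays $\gamma_{z'}$ in some direction, and let $J_\tau$ be the solution of \eqref{eq:jac} with the same initial values. Then $\dot F(J_\tau)$ vanishes to infinite order at $\tau=0$. It is entire in $\tau$, so
\begin{equation}\label{eq:F1}
\dot F(J_\tau)=0\quad\text{for all }\tau .
\end{equation}
Taking $f=f_\e$ and letting $\e\to0$, we see that \eqref{eq:F1} also holds for the broken fields \eqref{eq:jump}.

\medskip
{\it {\bf Step 5:} Recovery of the potential.}

For $0<s_0<L$ and $V\in T_{\gamma(s_0)}N$, let $Y_{s_0,V}$ be the field that vanishes for $s\le s_0$ and, for $s\ge s_0$, is the Jacobi field with value $0$ and derivative $V$ at $s_0$.

Take $q$ so large that the gaps between the crossings $s_1<\dots<s_m$ are less than $\delta$, and let $\beta$ be generic. Define linear functionals on $\V$ by
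\[
F_i(J)=\dot F\big(Y_{s_i,\,-\frac12K_iJ(s_i)}\big).
\]
They are well defined because $K_i\dot\gamma=0$, and $F_i$ vanishes on $\ell(s_i)$.

Every class in $\V$ is represented by a variation field $J$ as in Step 4. The corresponding broken field is $J$ plus one field of the form $Y_{s_i,V}$ for each jump. So \eqref{eq:F1} reads
\[
\dot F(J)+\tau\sum_{i=1}^mF_i\big((1+\tau Z_{i-1})\cdots(1+\tau Z_1)J\big)=0 .
\]
The coefficient of $\tau^m$ shows that $F_m$ vanishes on the range of $Z_{m-1}\cdots Z_1$, which is $\ell(s_{m-1})$. By \eqref{eq:trans}, $F_m=0$. The coefficient of $\tau^{m-1}$ now gives $F_{m-1}=0$ in the same way. Continuing, we find that $F_i=0$ for all $i$. By linearity, this holds for all $\beta$.

Suppose that $\zeta_a$ crosses $\gamma$ at $s_i$ in the direction $\theta$, and take $\beta$ with only $\beta_a$ non-zero and with $\Re(\beta_ac_{i,a})\neq0$. By Lemma \ref{lem:thin}, $K_i$ maps $\dot\gamma^\perp$ onto $\{\dot\gamma,\theta\}^\perp$. Hence
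\[
\dot F(Y_{s_0,V})=0\quad\text{for }V\in\{\dot\gamma(s_0),\theta\}^\perp
\]
when $s_0=s_i$. As $q\to\infty$, the pairs $(s_0,\theta)$ obtained in this way become dense. By continuity, the identity holds for all $0<s_0<L$ and all light-like directions $\theta\neq[\dot\gamma(s_0)]$.

Three distinct light-like directions are linearly independent, so two choices of $\theta$ give different hyperplanes of $\dot\gamma^\perp$. These span $\dot\gamma^\perp$. We may therefore take $V=\dot\gamma(s_0)$, for which $Y_{s_0,V}=(s-s_0)_+\dot\gamma$. This variation rescales the parameter of $\gamma$ after $s_0$, and so
\[
0=-\dot F\big((s-s_0)_+\dot\gamma\big)=\int_{s_0}^Lp_0(\gamma(s))\,ds+\frac{p_+(\gamma(L))}{|g(\dot\gamma(L),\nu)|}.
\]
Since $s_0$ is arbitrary, $p_0=0$ on $\gamma$ and $p_+(\gamma(L))=0$. Then \eqref{eq:F0} gives $p_-(\gamma(0))=0$. As $\gamma$ is arbitrary, $B_1=B_2$ and $r_1=r_2$.

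In terms of the original systems, we have shown that $\tilde A=A_1$, $\tilde B=B_1$ and $\tilde r=0$ in \eqref{eq:transf}. This gives \eqref{eq:gauge} and $\p_\nu\Omega=0$, and completes the proof.
\end{proof}

Theorem \ref{thm:model} is the case $n=3$, $a_j=1$, $d_j=0$. Here $A_j=\omega_j^{\kappa-3}$ is smooth on $N_j$, and \eqref{eq:gaugephys} gives $\Theta^{\kappa-3}=1$.

\subsection{Interactions of bounded order}

The next proof uses the Thue--Morse words, in the way they are used for identities in nilpotent groups \cite{NT}.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
We use the cylinders of Example 1, on which $A=a$. Choose two different positive smooth functions $A_0$ and $A_0'$ on $[0,2\pi]\times\mathbb S^3$ that equal one near the boundary. Define $A_{m+1}$ by placing $A_m'$ after $A_m$ in time, and $A_{m+1}'$ by placing $A_m$ after $A_m'$. Then $A_m\neq A_m'$ are positive smooth functions on $[0,2^{m+1}\pi]\times\mathbb S^3$. Their scattering operators satisfy
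\[
S_{m+1}=S_m'\circ S_m,\qquad S_{m+1}'=S_m\circ S_m' .
\]

By \eqref{eq:period}, all these analytic maps are of the form $h+O(\|h\|^3)$. If $S_m'=S_m+\varrho$ with $\varrho(h)=O(\|h\|^l)$ and $l\geq3$, then both $S_{m+1}$ and $S_{m+1}'$ equal $S_m\circ S_m+\varrho+O(\|h\|^{l+2})$. By induction, $S_m-S_m'=O(\|h\|^{2m+3})$.

Finally, a conformal diffeomorphism of $N$ that fixes $\p N$ pointwise has differential equal to the identity on $\I^-$. It therefore maps each ray to itself and preserves skies and ranks, so it is the identity. Hence $A_m$ and $A_m'$ are not related by \eqref{eq:gauge}.
\end{proof}

\subsection{Questions that remain open}

The condition $\kappa\ge3$ is used in Theorem \ref{thm:red}: for $\kappa=2$, two beams induce a source rather than a potential. We also use that $D$ is smooth up to infinity, which excludes a non-zero constant $d$ on an asymptotically de Sitter space. Quadratic or more general non-linearities, non-conformal masses and data on parts of $\I^\pm$ are not treated here.

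\appendix
\section{Gaussian beams}\label{sec:app}

We recall the construction of Gaussian beams \cite{Ra}, see also \cite[Sec.~4]{FO}, with the parameter dependence used above. An \emph{initial phase} at $z=(y,\eta)\in T^*\I^-\setminus0$ is a smooth complex function $\psi$ near $y$ on $\I^-$ with $\psi(y)=0$, $d\psi(y)=\eta$ and $\Im\Hess\psi(y)>0$. We put
\[
C_\psi=|\eta|\,\pi^{n/2}\big(\det\Im\Hess\psi(y)\big)^{-1/2}.
\]

\begin{lemma}\label{lem:beam}
Let $Q,W\in C^\infty(N)$ be real, with $W=0$ near $y$, and let $x=x_{\tau,z}$. For small $\tau$ there is $U=e^{i\lambda\varphi}b$, with $b\sim\sum_{l\ge0}\lambda^{-l}b_l$ supported near the curve $x$, such that $\varphi$ and $b$ are smooth in $\tau$ and the following hold.
\begin{itemize}
\item[(i)] $(\square_g+Q+\tau\lambda^2W)U=O(\lambda^{-\infty})$ in $C^\infty(N)$, with all $\tau$-derivatives.
\item[(ii)] On the curve, $\varphi$ is real, $d\varphi=\dot x^\flat$ and $b_0\neq0$. On the support of $b$, $\Im\varphi$ is bounded below by a positive multiple of the squared distance to the curve. On $\I^-$, $\varphi=\psi$ and $b=1$ to infinite order at $y$. The functions $\varphi$ and $b_0$ do not depend on $Q$.
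\item[(iii)] The complexification of $d\alpha_\tau(z)$ maps the graph of $\Hess\psi(y)$ onto the graph of the Hessian of $\varphi|_{\I^+}$ at the endpoint of $x$.
\item[(iv)] For $\chi\in C^\infty(N)$, as $\lambda\to\infty$ and with all $\tau$-derivatives,
\begin{equation}\label{eq:flux}
\begin{aligned}
\lambda^{n/2}\int_N\chi|U|^2\,dV&\to C_\psi\int_{s_-}^{s_+}\chi(x(s))\,ds,\\
\lambda^{n/2}\int_{\I^\pm}\chi|U|^2\,dS&\to\frac{C_\psi\,\chi(x(s_\pm))}{|g(\dot x(s_\pm),\nu)|},
\end{aligned}
\end{equation}
where $x(s_\pm)\in\I^\pm$. The limits do not change if the terms $b_l$, $l\ge1$, are altered in either factor of $|U|^2=U\overline U$.
\end{itemize}
\end{lemma}

\begin{proof}
The left side of (i) equals $e^{i\lambda\varphi}$ times
\[
\lambda^2\big(g^{-1}(d\varphi,d\varphi)+\tau W\big)b-i\lambda\big(2g^{-1}(d\varphi,db)-b\,\square_g\varphi\big)+(\square_g+Q)b .
\]
Use coordinates $(t,y')$ near the curve, with $t=\mathbf t$. Since $\dot t>0$, the equation $g^{-1}(\xi,\xi)+\tau W=0$ can be solved near $\dot x^\flat$ in the form $\xi_t=-\mathsf h(t,y',\xi',\tau)$. The Hamiltonian flow of $\mathsf h$ from $t=-1$ to $t=1$ is $\alpha_\tau$.

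We solve $\p_t\varphi+\mathsf h(t,y',\p_{y'}\varphi,\tau)=0$ as a formal power series in $y'-y'(t)$, where $y'(t)$ is the curve. The quadratic term satisfies a Riccati equation. It is solved by transporting the graph of $\Hess\psi(y)$ with the linearized flow. This flow is real and symplectic, so the image remains the graph of a symmetric matrix with positive definite imaginary part. This gives (iii).

The higher Taylor coefficients of $\varphi$, and those of the $b_l$, satisfy linear differential equations along the curve. The equation for $b_0$ on the curve is homogeneous. All coefficients are smooth in $\tau$, and Borel's lemma gives $\varphi$ and $b$. The errors vanish to infinite order on the curve, and so do their $\tau$-derivatives. This proves (i) and (ii).

For (iv), substitute $y'=y'(t)+\lambda^{-1/2}Y$. For every $\tau$, the function $\Im\varphi$ vanishes to second order at $Y=0$. So the integrals converge with all $\tau$-derivatives, and only $b_0$ contributes to the limits. By (i) and Green's formula, the flux $\Im\int_{\{\mathbf t=t\}}\overline U\p_\nu U\,dS$ is independent of $t$ up to $O(\lambda^{-\infty})$, where $\nu$ is the future unit normal of the level set. Its leading term gives
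\[
|g(\dot x,\nu)|\,\lambda^{n/2}\int_{\{\mathbf t=t\}}|U|^2\,dS\to C_\psi ,
\]
the constant being evaluated at $t=-1$. Since $dV=|d\mathbf t|^{-1}dS\,dt$ and $|g(\dot x,\nu)|=|d\mathbf t|^{-1}\,dt/ds$, both limits in \eqref{eq:flux} follow.
\end{proof}

Let $\chi_0$ be a cut-off on $\I^-$ with small support that equals one near $y$. Let $|d\psi|$ denote the square root, near $|\eta|$, of the complex-bilinear square of $d\psi$ in the metric of $\I^-$. Define
\begin{equation}\label{eq:packet}
h_\lambda=\chi_0\,e^{i\lambda\psi}\,\big(1,\,-i\lambda|d\psi|\big).
\end{equation}

\begin{lemma}\label{lem:packet}
Let $Q,G\in C^\infty(N)$ depend smoothly on a parameter, and let $\varphi$ and $b_0$ be as in Lemma \ref{lem:beam} with $W=0$. The following estimates hold together with all derivatives in the parameter.
\begin{itemize}
\item[(i)] If $(\square_g+Q)w_\lambda=0$ and $\C^-w_\lambda=h_\lambda$, then $w_\lambda-e^{i\lambda\varphi}b_0$ is $O(\lambda^{-1})$ in $L^\infty(N)$ and $O(\lambda^{-1-n/4})$ in $L^2(N)$.
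\item[(ii)] If $(\square_g+Q)v_\lambda=Gw_\lambda$ and $\C^+v_\lambda=0$, then $v_\lambda=O(\lambda^{-1})$ in $L^\infty(N)$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider more generally Cauchy data $e^{i\lambda\psi}(\beta_0,\lambda\beta_1)$, where $\beta_0$ and $\beta_1$ are supported near $y$ and have expansions in non-positive powers of $\lambda$. The two roots of the eikonal equation give phases $\varphi^\pm$ that equal $\psi$ on $\I^-$ and satisfy $\p_\nu\varphi^\pm=\mp|d\psi|$ there, to infinite order at $y$. Here $\varphi^+=\varphi$.

We look for the solution in the form $\sum_\pm e^{i\lambda\varphi^\pm}b^\pm$. Matching the Cauchy data prescribes $b_l^++b_l^-$ and $|d\psi|(b_l^+-b_l^-)$ on $\I^-$ in terms of the data and the amplitudes $b^\pm_{l-1}$. The transport equations then determine $b_l^\pm$. By the energy estimates and Sobolev embedding, the exact solution differs from this sum by $O(\lambda^{-\infty})$ in $C^\infty(N)$. The parameter enters the amplitudes smoothly and does not enter the phases, so the same holds for the derivatives in the parameter.

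For the data \eqref{eq:packet}, we get $b_0^+=b_0$ and $b_0^-=0$. This proves (i).

In (ii), the source is a sum of two beams with phases $\varphi^\pm$, up to $O(\lambda^{-\infty})$. Solving the inhomogeneous transport equations gives a particular solution $\lambda^{-1}\sum_\pm e^{i\lambda\varphi^\pm}\tilde b^\pm$, up to the same error. Its Cauchy data on $\I^+$ are $\lambda^{-1}$ times a sum of two data of the general form above. The homogeneous solution with these data is $O(\lambda^{-1})$ by the same construction with time reversed. Subtracting it gives $v_\lambda$.
\end{proof}

\end{document}
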